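\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Fb}{\overline F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Sharp restriction in higher codimension]{Sharp restriction in higher codimension for finite fields, and explicit $\Lambda(r)$-sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mockenhaupt and Tao found two necessary conditions for a restriction estimate on an $m$-dimensional variety in $F^n$, where $F$ is a finite field. They proved that these are sufficient for the moment curve, whose critical exponent $2n/m$ is an even integer. We prove that they are sufficient for an explicit family of varieties whenever $n\equiv 1 \pmod m$. This gives explicit $\Lambda(r)$-sets of the largest possible size for every odd integer $r\ge3$, and more generally for all $r=2a+2/m$. The proof combines the polynomial method with the hard Lefschetz theorem.
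\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Fourier restriction problem for varieties of high codimension in $F^n$, where $F$ is a finite field. The problem was posed by Mockenhaupt and Tao \cite{MT}. They observed that the extension operator of an $m$-dimensional variety can map $L^2$ to $L^r$ only if $r\ge 2n/m$, and that the endpoint estimate makes the variety a $\Lambda(r)$-set of maximal size. They proved this estimate for the moment curve, where $r$ is even and one can count solutions of equations. They conjectured it for the paraboloid in $F^3$ when $-1$ is not a square.

Later work has dealt mostly with quadrics. For that paraboloid over prime fields, the range $r>18/5$ of \cite{MT} was extended by Rudnev and Shkredov \cite{RS}, among others, and then to $r>10/3$ by Lewko \cite{Le1,Le2}; see also \cite{MX}. Optimal $L^2$ estimates are known for many paraboloids and spheres in even dimensions \cite{IKL,Le1,PX}, but there affine subspaces force $r>2n/m$. In the literature known to us, the exponent $2n/m$ has been reached only when it is an even integer.

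The same parity barrier is familiar for sets of integers. Rudin \cite{Ru} constructed $\Lambda(r)$-sets of size about $N^{2/r}$ in $[1,N]$ for even $r$. For the other exponents such sets exist by a theorem of Bourgain \cite{Bo} (see also \cite{Ta}), but they are chosen at random. The nearest explicit result is the recent theorem of Deng, Fan, Guo, Guo and Luo \cite{DFGGL} that the integer parabola is a $\Lambda(r)$-set for $r<6$. That set has the size appropriate to $r=6$, where the estimate fails.

We reach the endpoint for an explicit $m$-dimensional variety whenever $m$ divides $n-1$. The precise statements are in Section \ref{rest}. A typical case is the following. Let $q\equiv1\pmod{37}$ be a large prime, and let $c\in F=\Z/q\Z$ not be a $37$th power. Then the surface
$$
S=\Big\{\frac{(1,s,s^2,s^3,s^4)}{s^{37}-c}+\frac{(1,t,t^2,t^3,t^4)}{t^{37}-2^{37}c}: s,t\in F\Big\}\subset F^5
$$
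satisfies, with an absolute constant $C$,
$$
\Big(q^{-5}\sum_{x\in F^5}\Big|\sum_{\xi\in S}c_\xi e^{2\pi i x\cdot\xi/q}\Big|^5\Big)^{1/5}\le C\Big(\sum_{\xi\in S}|c_\xi|^2\Big)^{1/2}.
$$

In Section \ref{curves} we take a power of the exponential sum, so that its frequencies lie on a hypersurface with no rational point at infinity. In Section \ref{poly} we reduce the estimate for such hypersurfaces to a bound for the $L^2$ mass on the zero set of a polynomial, linear in the degree. This bound is proved in Sections \ref{variety}--\ref{proof}. If it failed, a high fibre power of a certain family of varieties would violate the hard Lefschetz theorem.

Several ideas come from elsewhere. The polynomial method entered this subject with Dvir \cite{Dv}, and our use of it to represent a weight is modelled on \cite{EOT,Gu}. The Frobenius roots in Section \ref{poly} are taken from the theory of test ideals \cite{BMS}. The variety in Section \ref{variety} is of Deligne--Lusztig type \cite{DL}. Bounding exponential sums by intersection theory goes back to Weil. Hard Lefschetz has been used to obtain positivity by McMullen \cite{Mc}, by de Cataldo and Migliorini \cite{dCM}, and in positive characteristic by Ito \cite{It}.

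We do not treat general varieties, nor the other residues of $n$ modulo $m$.

\section{General notation}

The field $F$ has $q$ elements, $\Fb$ is its algebraic closure, and $e$ is a non-trivial additive character of $F$. A point is \emph{rational} if it is defined over $F$. Constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $n$.

For a function $G$ on $F^n$ we put $\|G\|_r:=(q^{-n}\sum_x|G(x)|^r)^{1/r}$. We say that $G$ has \emph{spectrum in} $S\subset F^n$ if $G(x)=\sum_{\xi\in S}c_\xi e(x\cdot\xi)$. The \emph{$\Lambda(r)$-constant} of $S$ is the supremum of $\|G\|_r/\|G\|_2$ over such $G$. It is defined in the same way for subsets of $\Z^n$, using the torus $\T^n$.

We write $\ord_z f$ for the order of vanishing of a polynomial $f$ at $z$. For $Q\in\Fb[\xi_1,\dots,\xi_n]$ we put $Z(Q):=\{\xi\in F^n:Q(\xi)=0\}$. If $Q$ has degree $k\ge1$, we call it \emph{anisotropic} when its homogeneous part of degree $k$ has no zero in $F^n\setminus\{0\}$.

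\section{The restriction problem}\label{rest}

Give a non-empty set $S\subset F^n$ its uniform probability measure $d\sigma$, and put $(g\,d\sigma)^\vee(x):=|S|^{-1}\sum_{\xi\in S}g(\xi)e(x\cdot\xi)$. As in \cite{MT}, let $R^*(p\to r)$ be the norm of this operator from $L^p(S,d\sigma)$ to $L^r$ of counting measure on $F^n$. If $|S|\sim q^m$, then by \cite[Section 4]{MT} this norm can stay bounded as $q\to\infty$ only when
\begin{equation}\label{nec}
r\ge\frac{2n}{m}\qquad\text{and}\qquad r\ge\frac{np'}{m}.
\end{equation}

Fix integers $a,m\ge1$. Put $n:=am+1$, and let $d$ be the least prime greater than $2^n$.

\begin{definition}
Distinct monic irreducible polynomials $P_1,\dots,P_m\in F[T]$ of degree $d$ are \emph{admissible} if the following holds. Whenever one selects $a$ of the roots of each $P_j$, the monic polynomial with these $am$ roots has its $n$ coefficients linearly independent over $F$.
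\end{definition}

\begin{theorem}\label{main}
Let $\chr(F)$ be sufficiently large depending on $n$. Then admissible families exist. If $q\equiv1\pmod d$ and $c\in F$ is not a $d$th power, one may take $P_j=T^d-j^dc$. For every admissible family, the set
$$
S:=\Big\{\sum_{j=1}^m\frac{(1,t_j,\dots,t_j^{n-1})}{P_j(t_j)}:t_1,\dots,t_m\in F\Big\}
$$
has $|S|\sim q^m$ and has $\Lambda(2n/m)$-constant $O(1)$. Moreover $R^*(p\to r)\lesssim1$ in the whole range \eqref{nec}.
\end{theorem}

The analytic input is an estimate for hypersurfaces, in which no smoothness or curvature is assumed.

\begin{theorem}\label{hyper}
Let $n\ge2$ and $\chr(F)>n+1$, and let $Q$ be anisotropic of degree $k$. If $G$ has spectrum in $Z(Q)$, then
$$\|G\|_{2n/(n-1)}^2\le 4n(n+2)\,k\,\|G\|_2^2.$$
\end{theorem}

Before proving these theorems we record the consequence for the integers. Note that $2n/m=2a+2/m$, so that $m=2$ gives all the odd exponents.

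\begin{corollary}\label{int}
Let $r=2a+2/m$, let $q$ be a large prime, and regard $S$ as a subset of $\{0,\dots,q-1\}^n$. Put $N:=(2q)^n$. Then
$$A:=\Big\{\sum_{i=1}^n\xi_i(2q)^{i-1}:\xi\in S\Big\}\subset[0,N)$$
has $|A|\sim N^{2/r}$ and $\Lambda(r)$-constant $O(1)$. A union of translates of such sets is a $\Lambda(r)$-set which is not a $\Lambda(s)$-set for any $s>r$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the coefficients $c_\xi e^{2\pi i\theta\cdot\xi}$ and integrate the $r$th power over $\theta\in\T^n$. This shows that $S\subset\Z^n$ has $\Lambda(r)$-constant $O(1)$.

Let $G$ on $\T^n$ have spectrum in $S$, and let $K_j$ be the Fej\'er kernel of degree $j-1$. Convolution with $2K_{2q}-K_q$ in each variable fixes $G$. Hence $|G|^r\lesssim|G|^r*K$, where $K(\theta):=\prod_i(2K_{2q}+K_q)(\theta_i)$. The function $|G|^r*K$ has spectrum in $(-2q,2q)^n$, so its mean on the curve $(t,2qt,\dots,(2q)^{n-1}t)$ equals its mean on $\T^n$. This proves the claim about $A$.

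For each large $j$, place in $[2^j,2^{j+1})$ a translate of such a set with $N\sim2^j$. The union is a $\Lambda(r)$-set by the Littlewood--Paley and Minkowski inequalities. It is not a $\Lambda(s)$-set, since such a set has at most $CN^{2/s}$ points in an interval of length $N$ \cite{Ru}.
\end{proof}

\section{Sums of curves}\label{curves}

Here we deduce Theorem \ref{main} from Theorem \ref{hyper}. Put $V(T):=(1,T,\dots,T^{n-1})$ and $\gamma_j(T):=V(T)/P_j(T)$.

\begin{lemma}\label{sumset}
Let $P_1,\dots,P_m$ be admissible and $\chr(F)>a$. Then the map
$$(t_{ij})\mapsto\sum_{i=1}^a\sum_{j=1}^m\gamma_j(t_{ij})$$
from $F^{am}$ to $F^n$ has fibres of size $O(1)$. Its image lies in $Z(Q)$ for an anisotropic $Q$ of degree $O(1)$.
\end{lemma}

\begin{proof}
For a root $\theta$ of $P_j$ put $\zeta_\theta:=\sum_{i}(t_{ij}-\theta)^{-1}$. By partial fractions our map equals $\pi(\zeta)$, where
$$\pi(\zeta):=\sum_j\sum_{P_j(\theta)=0}\zeta_\theta\,V(\theta)/P_j'(\theta).$$
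Let the $t_{ij}$ range over $\Fb$, avoiding the poles, and let $Y\subset\PP^{md}$ be the closure of the resulting set of points $\zeta$. It is irreducible of degree $O(1)$.

The polynomial $U(T):=\prod_i(T-t_{ij})$ satisfies
\begin{equation}\label{ode}
U'(\theta)+\zeta_\theta U(\theta)=0\quad\text{whenever }P_j(\theta)=0.
\end{equation}
The Wronskian of two monic solutions of degree $a$ has $d>2a$ zeros, so the two solutions coincide. Thus $\zeta$ determines the $t_{ij}$ up to order, and $\dim Y=am=n-1$.

If $\theta_0,\dots,\theta_a$ are distinct roots of $P_j$, then \eqref{ode} also shows that
$$\det\big(\zeta_{\theta_i}\theta_i^l+l\theta_i^{l-1}\big)_{0\le i,l\le a}=0$$
on $Y$. The leading term of this determinant is a non-zero multiple of $\prod_i\zeta_{\theta_i}$. So a point $\zeta$ of $Y$ at infinity has at most $a$ non-zero coordinates for each $j$. For such a point $\pi(\zeta)$ is a non-trivial combination of at most $n-1$ distinct Vandermonde vectors, and is therefore non-zero. It is also orthogonal to the coefficient vector of one of the polynomials in the definition of admissibility. Hence it is not proportional to a vector in $F^n$.

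It follows that $\pi$ is a linear projection whose centre misses $Y$. Its fibres on $Y$ have at most $\deg Y$ points, and its image is a hypersurface of degree at most $\deg Y$ with no rational point at infinity. Let $Q$ be the equation of this hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first find admissible families. Take variables $\alpha_{j,i}$ with $1\le j\le m$ and $i\in\Z/d\Z$. Select $a$ of them for each $j$, and let $s_0,\dots,s_{n-1}$ be the elementary symmetric functions of those selected. Let $\omega$ be a primitive $d$th root of unity. At $\alpha_{j,i}=j\omega^i$, each $s_l$ is a sum of fewer than $d$ powers of $\omega$ with positive integer coefficients. As $d$ is prime, this is non-zero in characteristic zero, and so also in large characteristic.

If $q\equiv1\pmod d$ and $\theta^d=c$, then $\omega\in F$ and $T^d-j^dc$ has the roots $j\omega^i\theta$. The coefficients in question are then non-zero $F$-multiples of $1,\theta,\dots,\theta^{n-1}$, which are independent.

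For general $F$, let $\tau$ be the shift $\alpha_{j,i}\mapsto\alpha_{j,i+1}$. At the point above, $\det(\tau^is_l)_{0\le i,l<n}$ equals $\det(\omega^{il})\prod_l s_l\ne0$. So the product of these determinants over all selections, and of all differences of the variables, is a non-zero polynomial of degree $O(1)$. Substitute $\alpha_{j,i}=\alpha_j^{q^i}$, with $\alpha_j$ in the extension of $F$ of degree $d$. In terms of the $F$-coordinates of the $\alpha_j$ this is an invertible linear change of variables. Thus the product is non-zero for some choice of coordinates in a set of size $O(1)$. The minimal polynomials of these $\alpha_j$ are admissible, since an $F$-linear relation among the $s_l$ would make the determinant vanish.

Now fix an admissible family. Lemma \ref{sumset} gives $|S|\sim q^m$. If $G$ has spectrum in $S$, then $G^a$ has spectrum in $Z(Q)$. Each frequency of $G^a$ arises in $O(1)$ ways, so $\|G^a\|_2\lesssim\|G\|_2^a$ by Cauchy--Schwarz. Theorem \ref{hyper} gives
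$$\|G\|_{2n/m}^a=\|G^a\|_{2n/(n-1)}\lesssim\|G^a\|_2\lesssim\|G\|_2^a.$$
Since $|S|\sim q^m$, this is the bound $R^*(2\to2n/m)\lesssim1$. The rest of \eqref{nec} follows by interpolation with $R^*(1\to\infty)=1$ and monotonicity in $p$ and $r$.
\end{proof}

\section{The polynomial method}\label{poly}

The central estimate of the paper is the following.

\begin{proposition}\label{trace}
Let $Q$ be anisotropic of degree $k$, and let $\Phi_1,\dots,\Phi_J\in F[x_1,\dots,x_n]$ be non-zero polynomials of degree at most $D<q/k$. Let $X\subset F^n$ be the disjoint union of $X_1,\dots,X_J$, and attach an integer $\kappa_z\ge1$ to each $z\in X$. Suppose that for every $z\in X_j$:
\begin{itemize}
\item[(i)] the lowest order part of $\Phi_j$ at $z$ is a non-zero multiple of $(\nu_z\cdot(x-z))^{\kappa_z}$, for some $\nu_z\in F^n\setminus\{0\}$;
\item[(ii)] $\ord_z\Phi_i>\kappa_z$ for all $i<j$.
\end{itemize}
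Then every $G$ with spectrum in $Z(Q)$ satisfies
\begin{equation}\label{tr}
\sum_{z\in X}\kappa_z|G(z)|^2\le\frac{kD}{q}\sum_{x\in F^n}|G(x)|^2.
\end{equation}
\end{proposition}

The case $J=1$, $\kappa_z=1$ already has considerable content. Identify $F^n$ with the extension field of degree $n<q$, let $X$ and $Z(Q)$ both be the group of elements of norm one, and let the coefficients of $G$ be a character of this group. Then $k=D=n$, and for $q>n^2$ the estimate \eqref{tr} is exactly Deligne's bound $nq^{(n-1)/2}$ for the corresponding Kloosterman sums.

To apply the proposition to an arbitrary polynomial we need a lemma.

\begin{lemma}\label{peel}
Let $\chr(F)>n+1$, let $f\in F[x]$ be non-zero of degree $D$, and let $Y\subset F^n$ be a non-empty set of zeros of $f$. Put $\kappa:=\min_{y\in Y}\ord_yf$. Then there is $g\in F[x]$ of degree at most $(n+2)D/\kappa$ such that each $y\in Y$ satisfies one of
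\begin{itemize}
\item[(a)] $\ord_yg=1$ and $\ord_yf<2\kappa$;
\item[(b)] $\ord_y(g^\kappa)>\ord_yf$.
\end{itemize}
Moreover {\rm(a)} holds for at least one $y$.
\end{lemma}

\begin{proof}
Let $P\ge D$ be a power of $q$, and put $t:=\lceil(n+1)P/\kappa\rceil<(n+2)P/\kappa$. Write
$$f^t=\sum_{\alpha\in\{0,\dots,P-1\}^n}x^\alpha g_\alpha^P,\qquad g_\alpha\in F[x].$$
Then $\deg g_\alpha\le tD/P\le(n+2)D/\kappa$. Put $o(y):=\min_\alpha\ord_yg_\alpha$. We claim that
$$P\,o(y)\le t\ord_yf\le P\,o(y)+n(P-1).$$
At $y=0$ this holds because different $\alpha$ contribute different monomials. A rational translation changes the $g_\alpha$ by an invertible linear transformation, so it holds for all $y\in F^n$.

Put $\rho(y):=(\ord_yf)/\kappa$. On $Y$ we get $o(y)>(n+1)\rho(y)-n\ge1$, and $j:=\min_Yo$ is at most $n+1$. Choose $g_\alpha$ with order $j$ at some point of $Y$. Since $\chr(F)>j$, some partial derivative $g$ of $g_\alpha$ of order $j-1$ has a simple zero there. On $Y$ we have $\ord_yg\ge\max(1,o(y)-n)$. If $\rho(y)\ge2$ this exceeds $\rho(y)$, and (b) holds. If $\rho(y)<2$, then (a) holds when $\ord_yg=1$, and (b) holds otherwise.
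\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
Let $f\neq0$ have degree at most $D$, with $(n+2)D<q/k$. Apply Lemma \ref{peel} to the set of its rational zeros. Put $\Phi_1:=g^\kappa$, let $X_1$ be the set where (a) holds, and put $\kappa_z:=\kappa$ on $X_1$. Remove $X_1$ and repeat until no zeros remain. We always have $\kappa_z\le\ord_zf<2\kappa_z$, so (b) gives hypothesis (ii). Proposition \ref{trace} yields
\begin{equation}\label{mult}
\sum_z(\ord_zf)\,|G(z)|^2\le\frac{2(n+2)kD}{q}\sum_x|G(x)|^2.
\end{equation}

Let $w\ge0$ satisfy $\|w\|_n=1$. Put $\eps:=(2n(n+2)k)^{-1}$ and $D:=\lfloor n\eps q\rfloor$. Vanishing to order $\lfloor\eps w(z)\rfloor$ at every $z$ imposes at most $\sum_z(\eps w(z))^n=(\eps q)^n<\binom{D+n}{n}$ linear conditions. So some non-zero $f$ of degree at most $D$ does this. Since $\eps w(z)\le1+\ord_zf$, we obtain from \eqref{mult} that $\eps\sum w|G|^2\le2\sum|G|^2$. The theorem follows by duality.
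\end{proof}

We shall prove Proposition \ref{trace} first for $J=1$. The general case also uses the following consequence of that case.

\begin{lemma}\label{support}
Assume Proposition \ref{trace} for $J=1$, in all dimensions. Let $Q$ be anisotropic of degree $k$, and let $G\ne0$ have spectrum in $Z(Q)$. Then no non-zero $f\in F[x]$ of degree less than $q/k$ vanishes on the support of $G$.
\end{lemma}

\begin{proof}
Take such an $f$ of least degree. It is not a power, so it has a non-zero partial derivative, and this cannot vanish on the whole support. Thus the points with $\nabla f\neq0$ carry a proportion $\beta>0$ of $\sum|G|^2$.

Choose $c_1,\dots,c_R\in\Fb$ linearly independent over the field generated by $F$ and the coefficients of $Q$. Then $\sum_ic_iQ(\xi^{(i)})$ is anisotropic in $nR$ variables, and it vanishes on the spectrum of $\prod_iG(x^{(i)})$. Applying \eqref{tr} with $\Phi_1:=\sum_if(x^{(i)})$ gives $1-(1-\beta)^R\le k\deg f/q<1$. This is false for large $R$.
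\end{proof}

\section{An incidence variety}\label{variety}

From now on varieties are over $\Fb$, and $H^*$ is \'etale cohomology with coefficients in $\Q_\ell$, where $\ell\ne\chr(F)$. We suppress Tate twists and identify Cartier divisors with their classes. A class and its pull-backs share the same symbol. We fix an anisotropic $Q$ of degree $k$, and put $\mu:=2n$.

Let $\PP:=\PP^{\mu+2}$ have coordinates $z=[x_0:x:s:x']$, where $x\in\Fb{}^n$ and $x'\in\Fb{}^{n+1}$. Let $\eta=[u:\xi:\sigma:\xi']$ be the dual coordinates. Let $\Omega$ be the set of rational points of $\PP$ with $x_0=1$. Consider the hypersurface
$$V:=\Big\{\eta:\ \sigma^kQ(\xi/\sigma)+\sum_{i=1}^{n+1}\xi_i'R_i(\eta)=0\Big\},$$
where the $R_i$ are general forms of degree $k-1$ over $\Fb$.

The extra variables make $V$ and all the sections $V\cap z^\perp$, $z\in\Omega$, smooth. This is clear for $k=1$. For $k\ge2$, the $1$-jet of the equation can be prescribed freely at any point with $\xi'\ne0$, so the usual dimension count applies there. The part of $V$ with $\xi'=0$ has dimension $n$, so the $R_i$ have no common zero on it. There the differential is non-zero and has no $du$ component, so it is not proportional to $z$.

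A general $V$ also has no rational point with $\xi'\neq0$. Since $Q$ is anisotropic, the set $\Xi$ of its rational points consists of $[1:0:0:0]$ and the points $[u:\xi:1:0]$ with $u\in F$, $\xi\in Z(Q)$. For functions $g$ on $\Omega$ and $c$ on $\Xi$ we put
$$g^\sharp(\eta):=\sum_{z\in\Omega:\,z\cdot\eta=0}g(z),\qquad c^\flat(z):=\sum_{\eta\in\Xi:\,z\cdot\eta=0}c(\eta).$$
If $\sum g=0$, then summing over $u$ shows that $\sum g^\sharp=0$.

Let $\tilde V$ be the blow-up of $V$ at $\Xi$, with hyperplane class $h$ and exceptional divisors $b_\eta$. Write $\eta^q$ for the coordinatewise $q$th power. The planes spanned by $\eta$ and $\eta^q$ extend to a subbundle $\mathcal P$ of the trivial bundle on $\tilde V$. Indeed, in an affine chart near a point of $\Xi$ the entries of $\eta^q-\eta$ generate the maximal ideal. So $\eta$ and $(\eta^q-\eta)/\beta$ form a local basis, where $\beta$ is a local equation of the exceptional divisor. In particular the total Chern class of $\mathcal P^*$ is $(1+h)(1+qh-\sum b_\eta)$. Define
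$$M:=\{(z,\tilde\eta)\in\PP\times\tilde V:\ z\cdot\mathcal P_{\tilde\eta}=0\}.$$
This is a $\PP^\mu$-bundle over $\tilde V$, so it is smooth of dimension $2\mu+1$. The projection $\phi:M\to\PP$ is surjective. Let $H$ be the hyperplane class of $\PP$.

For $z\in\Omega$ we have $z\cdot\eta^q=(z\cdot\eta)^q$. Using the local basis above, we see that the scheme $A_z:=\phi^{-1}(z)$ is the strict transform of $V\cap z^\perp$. It is smooth of dimension $\mu$; let $\delta_z\in H^{2\mu+2}(M)$ be its class. Every $\alpha\in H^{2\mu}(M)$ can be written as $\alpha_0+H\alpha_1$ with $\alpha_0\in H^{2\mu}(\tilde V)$, and then
\begin{equation}\label{pair}
\int_M\alpha\,\delta_z=\int_{\tilde V}\alpha_0\Big(h-\sum_{z\cdot\eta=0}b_\eta\Big).
\end{equation}
The map $d\phi$ embeds the normal bundle $N_z$ of $A_z$ in $T_z\PP$ with corank one. Differentiating the equation $z\cdot\eta^q=0$ shows that $N_z$ is the kernel of the covector $\eta^q$. Hence its total Chern class is $(1+qh)^{-1}$.

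Call a hyperplane $\lambda$ through $z$ \emph{good} if it is not of the form $\eta^q$ with $\eta\in V$. A general hyperplane through $z$ is good. By our description of $\Xi$, so is any rational hyperplane through $z$ of the form $[u:\nu:0:0]$ with $\nu\ne0$.

\begin{lemma}\label{class}
Let $g:\Omega\to\Q$ have sum zero and support $X'$. Let $\tilde\PP$ be the blow-up of $\PP$ at $X'$, and let $\tilde M\to\tilde\PP$ be the blow-up of $M$ along the $A_z$, $z\in X'$. Write $E_z$ for the exceptional divisors. Then there is $v\in H^{2\mu}(\tilde M)$, a rational polynomial in divisor classes, such that
\begin{equation}\label{vprop}
Hv=\sum_zg(z)\delta_z,\qquad E_zv=\frac{g^{\sharp\flat}(z)}{kq^\mu}\,\delta_z,\qquad\int_{\tilde M}Hv^2=\sum_\eta g^\sharp(\eta)^2.
\end{equation}
If $\lambda$ is a good hyperplane through $z\in X'$, then $v$ vanishes on the section $\{\lambda=0\}$ of $E_z=\PP(N_z)$.
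\end{lemma}

\begin{proof}
We have $hb_\eta=0$, and $b_\eta b_{\eta'}=0$ for $\eta\ne\eta'$. As $\mu$ is even, $b_\eta^{\mu+1}$ is the class of a point of $\tilde V$. Multiplying the projective bundle relation on $M$ by $b_\eta$ gives $\sum_{i=1}^{\mu+1}b_\eta^iH^{\mu+2-i}=0$. Put
$$v_0:=-\sum_\eta g^\sharp(\eta)\sum_{i=1}^{\mu}b_\eta^iH^{\mu-i}.$$
Then $H^2v_0=\sum_\eta g^\sharp(\eta)\,b_\eta^{\mu+1}H=0$. Therefore $\int_M\alpha Hv_0=-\sum_\eta g^\sharp(\eta)\int_{\tilde V}\alpha_0b_\eta$ for every $\alpha$. By \eqref{pair} and Poincar\'e duality, $Hv_0=\sum g(z)\delta_z$. Also $\int v_0\delta_z=g^{\sharp\flat}(z)$ by \eqref{pair}, so $\int Hv_0^2=\sum g\,g^{\sharp\flat}=\sum(g^\sharp)^2$.

Put $u_z:=g^{\sharp\flat}(z)/(kq^\mu)$, so that $v_0$ restricts to $u_z(qh)^\mu$ on $A_z$. Define
$$v:=v_0+\sum_{z\in X'}u_z\sum_{i=1}^\mu E_z^i(qh)^{\mu-i}.$$
Since $HE_z=0$, the first and third identities in \eqref{vprop} hold. On $E_z$ we have
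$$v=u_z\sum_{i=0}^\mu E_z^i(qh)^{\mu-i}=u_z\,c_\mu\big(N_z/\mathcal O(-1)\big).$$
This Chern class pushes forward to $\delta_z$ by \cite[Proposition 6.7(a)]{Fu}, which gives the second identity. Finally, a good $\lambda$ is non-zero on every fibre of $N_z$. So along $\{\lambda=0\}$ it is a nowhere vanishing functional on the rank $\mu$ bundle $N_z/\mathcal O(-1)$, and the top Chern class vanishes there.
\end{proof}

A polynomial $\Phi(x)$ of degree at most $D$ will be regarded as the form $x_0^D\Phi(x/x_0)$ on $\PP$.

\begin{lemma}\label{special}
Assume Proposition \ref{trace} for $J=1$. Let $\Phi\in F[x]$ be non-zero of degree at most $D<q/k$. Then every $\delta_z$, $z\in\Omega$, vanishes on $Z:=\phi^{-1}\{\Phi=0\}$.
\end{lemma}

\begin{proof}
Take any linear functional on $H^{2\mu+2}(Z)$, and let $\psi(z)$ be its value on $\delta_z$. Then $\psi(z)=0$ whenever $\Phi(z)\ne0$. By Poincar\'e duality and \eqref{pair}, $\psi=c_0+c^\flat$ for a constant $c_0$ and a function $c$ on $\Xi$. Embed $\Q_\ell$ in $\mathbf C$ and expand $c([u:\xi:1:0])$ in characters of $u$. This gives
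$$\psi(z)=c_1+\sum_{\tau\in F\setminus\{0\}}e(\tau s)\,G_\tau(\tau x),$$
where each $G_\tau$ has spectrum in $Z(Q)$. Wherever $\Phi(x)\ne0$ this vanishes for all $s$, so $c_1$ and all the $G_\tau(\tau x)$ vanish there. Such $x$ exist since $D<q$, so $c_1=0$. By Lemma \ref{support}, $G_\tau=0$. Thus $\psi=0$.
\end{proof}

\section{General cohomological facts}

We use two results of \cite[5.3.8, 5.4.5, 5.4.10]{BBD}. If $f:Y\to B$ is a projective morphism and $Y$ is smooth, then $Rf_*\Q_\ell$ is a direct sum of shifts of its perverse cohomology sheaves $\mathcal K$, and these are semisimple (the decomposition theorem). If $B$ is projective and $L$ is ample on $B$, then $L^j:H^{-j}(B,\mathcal K)\to H^j(B,\mathcal K)$ is bijective for $j\ge0$ (hard Lefschetz).

\begin{lemma}\label{HL}
Let $f:Y\to B$ be a morphism of projective varieties, with $Y$ irreducible of dimension $2j+1$. Let $L$ be an ample $\Q$-divisor on $B$, and let $\gamma\in H^{2j}(Y)$ satisfy $L\gamma=0$. Then $\int_Y\gamma^2\alpha=0$ for all $\alpha\in H^2(B)$.
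\end{lemma}

\begin{proof}
After passing to an alteration \cite{dJ} we may assume that $Y$ is smooth. Write $Rf_*\Q_\ell[2j+1]=\bigoplus_i\mathcal K_i[-i]$ with $\mathcal K_i$ perverse. Then $\gamma$ has components in the groups $H^{-1-i}(B,\mathcal K_i)$, on which $L$ is injective for $i\ge0$. So $\gamma$ lies in the cohomology of $\mathcal K_-:=\bigoplus_{i<0}\mathcal K_i[-i]$, and so does $\alpha\gamma$. The Poincar\'e pairing on this summand comes from a morphism from $\mathcal K_-$ to its Verdier dual. That morphism is zero, since its source lies in negative and its target in positive perverse degrees.
\end{proof}

\begin{lemma}\label{local}
Let $Y$ be projective, $\Delta$ an effective Cartier divisor on $Y$, and $Z\subset Y$ closed. Let $O\subset\Delta\cap Z$ be open in both $\Delta$ and $Z$, and suppose that the class of $\Delta$ vanishes on $O$. If $\gamma\in H^j(Y)$ vanishes on $\Delta\setminus O$, then $\Delta\gamma$ vanishes on $Z$.
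\end{lemma}

\begin{proof}
Let $U$ be the complement of $(\Delta\cup Z)\setminus O$. It is open, and $U\cap\Delta=U\cap Z=O$. The class $\gamma|_\Delta$ comes from some $\gamma_0\in H^j_c(O)$. So $\Delta\gamma$ comes from the Gysin image of $\gamma_0$ in $H_c^{j+2}(U)$. Its restriction to $Z$ then comes from $\Delta|_O\cdot\gamma_0\in H_c^{j+2}(O)$, which is zero.
\end{proof}

Let $\pi:Y\to\PP^1$ be flat and projective. Call $\gamma\in H^{j+2}(Y)$ \emph{mobile} if it comes from $H^2(\PP^1,R^j\pi_*\Q_\ell)$. This group is the space of monodromy coinvariants of $H^j(Y_y)$, for a general fibre $Y_y$. So a mobile class is the Gysin image of some $\gamma_0\in H^j(Y_y)$. It depends only on the image of $\gamma_0$ in the coinvariants, and $\int_Y\gamma\alpha=\int_{Y_y}\gamma_0\alpha$ for all $\alpha$.

\begin{lemma}\label{mobile}
Let $\gamma\in H^{j+2}(Y)$ be a rational polynomial in Cartier divisor classes. Suppose that $\gamma$ vanishes on every fibre of $\pi$, and on $\pi^{-1}(U)$ for some non-empty open set $U$. Then $\gamma$ is mobile.
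\end{lemma}

\begin{proof}
By the Leray spectral sequence and the first assumption, it suffices to show that the image of $\gamma$ in $H^1(\PP^1,R^{j+1}\pi_*\Q_\ell)$ is zero. This image vanishes on $U$, so it comes from the local groups $H^1_y$ with $y\notin U$. Each of these is a quotient of the inertia invariants of the generic stalk. Choose a finite field over which everything is defined. The invariants have weights at most $j+1$ by \cite[1.8.1, 3.3.1]{De}, whereas $\gamma$ is a Frobenius eigenvector of weight $j+2$.
\end{proof}

\section{Proof of Proposition \ref{trace}}\label{proof}

Suppose that \eqref{tr} fails. We shall turn this into an exact relation in cohomology, and then amplify the relation until it contradicts Lemma \ref{HL}. The cases $J=1$ and $J>1$ differ only at one point of Step 3.

\medskip
\noindent\emph{Step 1: a rational relation.}
Regard $\kappa$ as a function on $\Omega$ which depends only on $x$ and is zero for $x\notin X$. Let $G=\sum c_\xi e(x\cdot\xi)$ violate \eqref{tr}. Put $c([u:\xi:1:0]):=c_\xi e(-u)$ and $c([1:0:0:0]):=0$. Then $c^\flat(z)=e(s)G(x)$, and so
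$$\sum_\Omega\kappa|c^\flat|^2=q^{n+2}\sum_{X}\kappa|G|^2>kDq^{2n+1}\sum_\xi|c_\xi|^2=kDq^\mu\sum_\Xi|c|^2.$$

Consider the functions $c$ which have sum zero and vanish at $[1:0:0:0]$. For these, $c^\flat$ has sum zero in the variable $s$, so $\kappa c^\flat$ has sum zero. Hence the symmetric operator $c\mapsto(\kappa c^\flat)^\sharp$ preserves this space. By the inequality above it has there a real eigenvector $c_0$ with eigenvalue $\Lambda>kDq^\mu$. The function $g_0:=\kappa c_0^\flat$ has sum zero, and $g_0/g_0^{\sharp\flat}=\kappa/\Lambda$ on its support $X'$.

Choose a rational $\rho>1$ with $\rho kDq^\mu<\Lambda$. Choose a rational function $g:\Omega\to\Q$ close to $g_0$, with sum zero and support $X'$. Then the numbers $w_z:=\rho kDq^\mu g(z)/g^{\sharp\flat}(z)$, $z\in X'$, are rational and satisfy $0<w_z<\kappa_z$. Lemma \ref{class} gives a class $v$ on $\tilde M$ with
\begin{equation}\label{rel}
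\sum_{z\in X'}w_zE_zv=\rho\,DHv,\qquad\int_{\tilde M}Hv^2\ne0.
\end{equation}
For $\alpha\in H^*(\tilde M)$ we write $\langle\alpha\rangle:=\int_{\tilde M}DHv\,\alpha$.

\medskip
\noindent\emph{Step 2: a family of hypersurfaces.}
Choose integers $0=i_1<\dots<i_{J+1}$ with $i_{j+1}>i_j+D(i_j+1)$. For general forms $\Psi,\Psi'$ of degree $D$ on $\PP$, put
$$t(y):=\sum_{j=1}^Jy^{i_j}\Phi_j+y^{i_{J+1}}(\Psi+y\Psi'),\qquad y\in\PP^1.$$
Then no $t(y)$ is the zero form, and $\Psi'(z)\ne0$ for $z\in X'$. Moreover, if $y\ne0$ and $t(y)$ vanishes at $z\in X'$, then it is smooth at $z$ with a good tangent hyperplane. To see this, note that these finitely many $y$ depend only on $\Psi(z)$ and $\Psi'(z)$, while $d\Psi(z)$ is free.

For $z\in X'$ lying over $X_j$, put $\gamma_z:=i_j+1$ and $n_z:=i_j+\gamma_z\kappa_z$. Let $\mathcal B$ be the blow-up of $\tilde\PP\times\PP^1$ along the disjoint subschemes $E_z\times\{y^{\gamma_z}=0\}$. Let $\mathcal M\to\mathcal B$ be the corresponding blow-up of $\tilde M\times\PP^1$. On both we have $E_z=E_z'+B_z$, where $E_z'\cong E_z\times\PP^1$ is the strict transform and $B_z$ is the exceptional Cartier divisor.

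Let $\mathcal Y$ be the closure in $\mathcal M$ of $\{t(y)=0,\ y\ne0\}$. It is flat over $\PP^1$. Its general fibre is the preimage under $\phi$ of a general hypersurface. This is integral by Bertini's theorem, as $\phi$ is surjective and $d\phi\ne0$.

Near a point of $E_z$, write the displacement from $z$ as $\tau_0\omega$, where $\tau_0$ is a local equation of $E_z$ and $\omega$ is a non-vanishing vector. In the chart containing $E'_z$ we have $\tau_0=y^{\gamma_z}\tau$ and $E_z'=\{\tau=0\}$. By (i), (ii) and the choice of the exponents,
\begin{equation}\label{chart}
t(y)=y^{n_z}\big(C\,\tau^{\kappa_z}\lambda_z(\omega)^{\kappa_z}+y\cdot(\text{regular})\big),\qquad C\ne0.
\end{equation}
Here $\lambda_z$ is the good hyperplane given by $\nu_z$. The bracket is a local equation of $\mathcal Y$.

Thus $E_z'\cap\mathcal Y$ is the product of $E_z$ with the zero scheme of $y^{-n_z}t(y)(z)$. Each of its connected components is supported on a copy of $E_z$ in one fibre. In each copy, the complement $O$ of a good hyperplane section is open in that fibre. For $y=0$ this follows from \eqref{chart}, and for $y\ne0$ from the smoothness of $t(y)$ at $z$. We write $O_z$ for this set in the fibre $y=0$. That fibre has multiplicity $\kappa_z$ along $O_z$.

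\medskip
\noindent\emph{Step 3: an ample class.}
We claim that $E_z'v$ and $E_zv$ vanish on every fibre of $\mathcal Y$.

For $E_z'v$, apply Lemma \ref{local} to each connected component of $E_z'\cap\mathcal Y$. The class $v$ vanishes on the good hyperplane section by Lemma \ref{class}. The divisor class vanishes on $O$, because it is pulled back from $\mathcal B$, where $O$ maps to an affine space.

Over $y\ne0$ we have $E_z=E_z'$. The fibre $y=0$ maps into $\{\Phi_1=0\}\subset\tilde M$, so it remains to see that $E_zv$ vanishes on this set. If $J=1$, then $E_z\setminus\{\lambda_z=0\}$ is open in it by (i), and Lemma \ref{local} applies again. Once the proposition is proved for $J=1$, the claim for $J>1$ follows from Lemma \ref{special} and \eqref{vprop}.

Let $\Gamma$ be the class of a fibre over $\PP^1$. For rational $0<\eps_2\ll\eps_1\ll1$, the class
$$A:=H+\Gamma-\eps_1\sum_zw_zE_z-\eps_2\sum_z\frac{w_z}{n_z}B_z$$
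is ample on $\mathcal B$. By \eqref{rel}, $Av$ is a combination of $\Gamma v$, the $E_zv$ and the $E_z'v$. On $\mathcal Y$ these classes are supported on finitely many fibres and vanish on every fibre. So $Av$ is mobile by Lemma \ref{mobile}.

The map $\mathcal Y\to\tilde M$ has degree $i_{J+1}+1$. It pushes $\Gamma$ forward to $DH$, and by Step 2 it pushes $B_z$ forward to $n_zE_z$. The projection formula and \eqref{rel} now give
\begin{equation}\label{beta}
\int_{\mathcal Y}Av\,\alpha=\beta\langle\alpha\rangle\quad\text{for all }\alpha\in H^*(\tilde M),
\end{equation}
where $\beta=1+(i_{J+1}+1)(D^{-1}-\eps_1\rho)-\eps_2\rho$ is a positive rational number.

Let $\mathcal I$ be the ideal on $\mathcal B$ of the disjoint subschemes $\kappa_zE_z'\cap\{y=0\}$. Multiply $A$ and $\beta$ by a large integer, so that $A$ is Cartier and $\mathcal I(A)$ is globally generated. Neither $A$ nor $\beta$ depends on $\Psi,\Psi'$.

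\medskip
\noindent\emph{Step 4: the fibre power and its monodromy.}
Since $\rho>1$, we can fix $R$ so large that
$$\eps:=R\beta\rho^{-R}<1.$$
Take $R$ jointly general pairs $(\Psi_i,\Psi_i')$, with families $t_i(y)$ and $\mathcal Y_i$. Let $\mathcal X$ be the fibre product of the $\mathcal Y_i$ over $\PP^1$. It is flat with integral general fibre, so it is integral of dimension $2\mu R+1$. We claim:

\smallskip
$(*)$ \emph{If a class of degree $2\mu R$ on a general fibre of $\mathcal X$ is orthogonal to all classes from $\tilde M^R$, then it is zero in the monodromy coinvariants.}
\smallskip

Let $T$ be the affine space of $R$-tuples of forms of degree $D$. Over $T$ lies the family of products of their zero sets in $\tilde M$. Its total space is a vector bundle over $\tilde M^R$, hence smooth. Let $T^\circ$ be a dense open set over which the fibres are integral and the cohomology sheaves are locally constant. By Verdier duality, the fibres over $T^\circ$ satisfy Poincar\'e duality. By the decomposition theorem, the invariant classes lie in constant direct summands on $T$. They therefore extend to the total space, and so come from $\tilde M^R$. Since coinvariants are dual to invariants, $(*)$ holds for the monodromy of $T^\circ$.

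It remains to show that a general curve $y\mapsto(t_i(y))_i$ has the same coinvariants as $T^\circ$. Their dimension is a constructible function on the space $W$ of all $(\Psi_i,\Psi_i')_i$, so we may consider the geometric generic curve. Let $T'\to T^\circ$ be a connected finite \'etale cover, and let $C\to W$ be the family of its pull-backs to our curves, with $y\ne0,\infty$. For distinct $y_1,y_2$ of this kind, evaluation at $(y_1,y_2)$ is an isomorphism $W\to T\times T$. So the dense open part of $C\times_WC$ where $y_1\ne y_2$ is $\{(y_1,y_2)\}\times T'\times T'$, which is irreducible. Hence the generic fibre of $C\to W$ is geometrically irreducible. The fundamental group of the generic curve thus surjects onto that of $T^\circ$, and $(*)$ follows.

\medskip
\noindent\emph{Step 5: the contradiction.}
Let $\mathcal B'$ be the blow-up of the $R$-fold fibre power of $\mathcal B$ along the sum of the $R$ pull-backs of $\mathcal I$. Let $\mathcal X'\to\mathcal B'$ be the corresponding blow-up of $\mathcal X$. The exceptional divisor is a disjoint union of Cartier divisors $\Delta_{\mathbf z}$ over $y=0$, indexed by $\mathbf z=(z_1,\dots,z_R)\in(X')^R$. Let $A_i$ and $v_i$ be the pull-backs of $A$ and $v$ from the $i$th factor. Put
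$$\mathbf v:=v_1\cdots v_R,\qquad w_{\mathbf z}:=\prod_i\frac{w_{z_i}}{\kappa_{z_i}}\in(0,1),\qquad L:=\sum_iA_i-\eps\sum_{\mathbf z}w_{\mathbf z}\Delta_{\mathbf z}.$$

\emph{The class $L$ is ample on $\mathcal B'$.} The classes $\sum A_i$ and $\sum A_i-\sum\Delta_{\mathbf z}$ are globally generated. Hence $\sum A_i-\sum w_{\mathbf z}\Delta_{\mathbf z}$ is nef. Indeed, on a curve inside some $\Delta_{\mathbf z}$ it is a convex combination of these two classes, and on any other curve it has at least the degree of the second. So $L$ would be nef for $\eps=1$. It is ample for all small $\eps>0$, and therefore for all $0<\eps<1$.

\emph{The class $L\mathbf v$ is mobile on $\mathcal X'$.} The terms $A_i\mathbf v$ satisfy the hypotheses of Lemma \ref{mobile} by Step 3. For $\Delta_{\mathbf z}\mathbf v$, put $O:=\prod_iO_{z_i}$. By \eqref{chart}, the ideal that we blew up is generated by $y$ near $O$. So $\mathcal X'\to\mathcal X$ is an isomorphism there, and $\Delta_{\mathbf z}$ agrees there with the fibre $y=0$. Each $v|_{E_{z_i}}$ comes from $H^*_c(O_{z_i})$, so $\mathbf v$ vanishes on $\Delta_{\mathbf z}\setminus O$. Lemmas \ref{local} and \ref{mobile} now apply.

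\emph{The class $L\mathbf v$ is zero.} Let $\alpha=\alpha_1\otimes\dots\otimes\alpha_R$ be a class on $\tilde M^R$. Since $Av$ is a Gysin image from a general fibre, \eqref{beta} gives
$$\int_{\mathcal X'}A_i\mathbf v\,\alpha=\beta\prod_j\langle\alpha_j\rangle.$$
The cycle $\Delta_{\mathbf z}$ pushes forward to $\prod_i\kappa_{z_i}$ times $E_{z_1}\times\dots\times E_{z_R}$, because its components which miss $O$ have images of smaller dimension. So by \eqref{rel},
$$\sum_{\mathbf z}w_{\mathbf z}\int_{\mathcal X'}\Delta_{\mathbf z}\mathbf v\,\alpha=\prod_j\int_{\tilde M}\sum_zw_zE_zv\,\alpha_j=\rho^R\prod_j\langle\alpha_j\rangle.$$
Our choice of $\eps$ gives $\int_{\mathcal X'}L\mathbf v\,\alpha=0$. As $L\mathbf v$ is mobile, the K\"unneth formula and $(*)$ show that $L\mathbf v=0$.

Lemma \ref{HL}, applied to $\mathcal X'\to\mathcal B'$, now yields
$$0=\int_{\mathcal X'}\mathbf v^2\,\Gamma=\Big(D\int_{\tilde M}Hv^2\Big)^R.$$
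This contradicts \eqref{rel}. Proposition \ref{trace} is proved, and with it Theorems \ref{hyper} and \ref{main}. \qed

\medskip
Figure \ref{fig} places these theorems beside the earlier results. The congruence $n\equiv1\pmod m$ is needed to make an iterated sumset of $S$ a hypersurface. For the other non-zero residues one would want an analogue of Proposition \ref{trace} in higher codimension. We have not been able to prove the vanishing on the special fibre in Step 3 in that setting.

\begin{figure}[h]
\begin{tabular}{|l|l|l|}\hline
Variety & $R^*(2\to r)\lesssim1$ for & Necessary\\ \hline
moment curve in $F^n$ \cite{MT} & $r\ge2n$ & $r\ge2n$\\
paraboloid in $F^3$, $q\equiv3\ (4)$ prime \cite{Le2} & $r>10/3$ & $r\ge3$\\
Theorem \ref{main}, $m=2$, $n$ odd & $r\ge n$ & $r\ge n$\\
Theorem \ref{main}, $n\equiv1\pmod m$ & $r\ge2n/m$ & $r\ge2n/m$\\ \hline
\end{tabular}
\caption{Sufficient and necessary conditions for $L^2$ extension estimates.}\label{fig}
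\end{figure}

\end{document}
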